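\documentclass[11pt]{amsart}
\usepackage{amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Capa}{Cap}
\newcommand{\R}{\mathbf R}
\newcommand{\BB}{\mathbf B}
\newcommand{\HH}{\mathcal H}

\begin{document}
\title[The Dirichlet problem in a half space]{The Dirichlet problem for the minimal surface equation in a half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which continuous functions are boundary values of solutions of the minimal surface equation in the half space $\R^n_+$. If $n\leq 3$, all of them are. If $n\geq 4$, a solution exists if and only if neither the subgraph nor the epigraph of the boundary value is the union of a set which is thin at infinity and a set which supports a Hardy inequality. In particular, no solution has the boundary value $|x'|^2$. Whenever one solution exists, there is a family of solutions whose graphs foliate $\R^n_+\times\R$. For $n\leq 7$ we also characterize the unbounded mean convex domains in which every continuous boundary value is attained.
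\end{abstract}
\maketitle

\section{Introduction}
The Bernstein theorem for entire minimal graphs holds only up to dimension seven, but its counterpart with boundary holds in every dimension. Edelen and Wang \cite{EW} proved that a minimal graph over a convex domain $\Omega\subsetneq\R^n$ with linear boundary value is flat (see also \cite{JWZ19,DMYZ}). Jiang, Wang and Zhu \cite{JWZ} then allowed bounded and uniformly continuous perturbations of a linear boundary value. In a half space they found that solutions still exist and that their graphs form a foliation.

It is natural to ask what happens when the boundary value is an {\it arbitrary} continuous function. There are two cases:
\begin{itemize}
\item If the convex domain $\Omega$ is not a half space, a solution always exists, by the theory of generalized solutions of Miranda \cite{Mi} and Massari--Miranda \cite{MM}.
\item If $\Omega$ is a half space, that theory leaves open the possibility that approximating solutions diverge on a smaller half space.
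\end{itemize}
We settle the second case. It turns out that existence can fail, and that it does so precisely from dimension four on.

Let $n\geq2$, $\R^n_+=\{(x',x_n):x_n>0\}$ and $f\in C^0(\R^{n-1})$. We look for $u\in C^2(\R^n_+)\cap C^0(\overline{\R^n_+})$ satisfying
\begin{equation}\label{MSE}
\mathcal Mu:=\Div\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)=0\mbox{ in }\R^n_+
\end{equation}
and
\begin{equation}\label{BV}
u(x',0)=f(x').
\end{equation}
No condition is imposed at infinity.

For a compact set $S\subset\R^d$, $d\geq3$, let $\Capa(S)$ be the infimum of $\int|\nabla\varphi|^2$ over all $\varphi\in\Lip_c(\R^d)$ with $\varphi\geq1$ on $S$. Recall that a closed set $A\subset\R^d$ is {\it thin at infinity} if Wiener's integral converges (see \cite{AG}):
$$\int_1^\infty \Capa(A\cap\bar B_r)\,r^{1-d}\,dr<\infty .$$
We call a measurable set $K\subset\R^d$ {\it sparse} if there are a closed set $A$, thin at infinity, and a constant $\Lambda$ such that
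\begin{equation}\label{sparse}
\int_{K\setminus A}\varphi^2\leq\Lambda\int_{\R^d}|\nabla\varphi|^2\quad\mbox{for all }\varphi\in\Lip_c(\R^d).
\end{equation}
By Maz'ya's criterion \cite{Maz}, \eqref{sparse} holds for some $\Lambda$ exactly when $|S\cap K\setminus A|\leq C\Capa(S)$ for all compact $S$. Sparseness is preserved by rigid motions, dilations and finite unions.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $f\in C^0(\R^{n-1})$.
\begin{itemize}
\item[1.] If $n\leq3$, then \eqref{MSE}--\eqref{BV} has a solution.
\item[2.] If $n\geq4$, then \eqref{MSE}--\eqref{BV} has a solution if and only if neither $\{(x',t):t<f(x')\}$ nor $\{(x',t):t>f(x')\}$ is sparse in $\R^n$.
\item[3.] If \eqref{MSE}--\eqref{BV} has a solution, then it has a family of solutions $\{u_s\}_{s\in\R}$ such that $(x,s)\mapsto(x,u_s(x))$ is a locally bi-Lipschitz homeomorphism of $\R^n_+\times\R$ onto itself.
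\end{itemize}
\end{theorem}

Existence in unbounded planar domains was studied by Sa Earp and Rosenberg \cite{SR} and by Collin and Krust \cite{CK}, and we make no claim of novelty for $n=2$. In higher dimensions, the closest result on half spaces that we know of is that of \cite{JWZ}. The Massari--Miranda theorem is sometimes quoted for all unbounded convex domains, and Theorem \ref{main} shows that half spaces have to be excluded when $n\geq4$. The change between $n=3$ and $n=4$ parallels the one between the half space theorem of Hoffman and Meeks \cite{HM} and the higher dimensional catenoids, which lie in slabs. A different link between capacity and minimal graphs was found by Ding \cite{Ding}. We point out that, unlike in the setting of \cite{JWZ}, we do not assert that every solution is a leaf of the foliation.

The criterion is easy to apply.

\begin{corollary}\label{examples}
Let $n\geq4$.
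\begin{itemize}
\item[1.] If $|f(x')|\leq C(1+|x'|)$, then \eqref{MSE}--\eqref{BV} has a solution.
\item[2.] If $f(x')=\chi(|x'|)$ with $\chi$ strictly increasing and unbounded, then there is a solution if and only if
$$\int^\infty\min\Big\{1,\frac{\chi^{-1}(r)}{r}\Big\}^{n-3}\frac{dr}{r}=\infty .$$
Thus $|x'|^\alpha$, $\alpha>0$, is attained if and only if $\alpha\leq1$, and $|x'|\log^\beta(2+|x'|)$, $\beta>0$, is attained if and only if $\beta\leq1/(n-3)$.
\item[3.] If two continuous functions agree outside a set of finite measure, then both or neither are attained.
\end{itemize}
\end{corollary}

Jenkins and Serrin \cite{JS} proved that every continuous boundary value is attained in a bounded $C^2$ domain with nonnegative boundary mean curvature. Up to dimension seven, we can say exactly when this remains true without boundedness.

\begin{theorem}\label{meanconvex}
Let $\Omega\subsetneq\R^n$ be a mean convex $C^2$ domain, and consider the Dirichlet problem for $\mathcal Mu=0$ in $\Omega$.
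\begin{itemize}
\item[1.] If $n\leq3$, it is solvable for every continuous boundary value.
\item[2.] If $4\leq n\leq7$, it is solvable for every continuous boundary value if and only if $\Omega$ contains no half space.
\item[3.] If $n\geq4$ and $\Omega$ contains a half space, it has no solution with the boundary value $|x|^2$.
\end{itemize}
\end{theorem}

When $\Omega$ contains no half space, existence follows from Miranda's method and a theorem of Schoen and Simon. The new point is the obstruction. For $n\geq8$ we leave open whether there are further obstructions.

We reduce Theorem \ref{main} to two propositions. A {\it slab solution} with boundary value $f$ is a solution of $\mathcal Mu=0$ in $\{0<x_n<a\}$, for some $a<\infty$, which attains $f$ continuously on $\{x_n=0\}$ and tends to $+\infty$ locally uniformly as $x_n\to a$.

\begin{proposition}\label{slab}
If there is a slab solution with boundary value $f$, then $n\geq4$ and $\{t<f(x')\}$ is sparse.
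\end{proposition}

\begin{proposition}\label{nonex}
If $n\geq4$ and $\{t<f(x')\}$ is sparse, then \eqref{MSE}--\eqref{BV} has no solution.
\end{proposition}

The idea is to look at the graph from the boundary hyperplane and to regard $x_n$ as a height. This height is a positive harmonic function on the graph. If $\{t<f\}$ is small, most of the graph is a sheet lying over the hyperplane, and the height of this sheet is bounded. The graph need not be single-valued from this side, however. Pieces of $\{t<f\}$ of small measure can be covered by thin folds which the main sheet does not feel, and this is the origin of the Hardy inequality in \eqref{sparse}.

The paper is organized as follows. Section \ref{estimates} collects the basic estimates. In Section \ref{existence} we prove Proposition \ref{slab} and the existence statements, and in Section \ref{nonexistence} we prove Proposition \ref{nonex}. The foliation is constructed in Section \ref{foliation}, and Theorem \ref{meanconvex} is proved in Section \ref{mc}. Appendix \ref{app} lists the known results (K1)--(K6) that we use, and contains the proof of Corollary \ref{examples}.

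\section{Basic estimates: the graph seen from the boundary}\label{estimates}
In this section $u$ is either a slab solution of width $a$, or a solution of \eqref{MSE}--\eqref{BV}, in which case $a=\infty$. We write a point $(x,t)\in\R^{n+1}$ as
$$X=(y,z),\qquad y=(x',t)\in\R^n,\quad z=x_n .$$
Balls in $\R^{n+1}$ are denoted by $\BB_r$, and balls in lower dimensions by $B_r$. Constants $c,C$ depend only on $n$ unless we say otherwise. Let $\Sigma$ be the graph of $u$ over $\{0<x_n<a\}$, and set
$$E=\{0<z<a,\ t<u\}\cup\{z\geq a\},\qquad F=\{0<z<a,\ t>u\}.$$
These are open sets of locally finite perimeter. Their traces on $\{z=0\}$ are $K:=\{t<f(x')\}$ and its complement, up to null sets.

In the coordinates $(x,t)$, let $\xi=(\nabla u,-1)/\sqrt{1+|\nabla u|^2}$. This is a divergence free unit vector field in $\{0<z<a\}$, and on $\Sigma$ it is the normal pointing into $E$. In the coordinates $(y,z)$ we write $\xi=(\xi',\xi_z)$. Note that
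$$|\xi'|^2=1-\xi_z^2\leq2(1-\xi_z),\qquad |\nabla^\Sigma z|=|\xi'|\ \mbox{ on }\Sigma .$$
Since $\xi$ is bounded and divergence free, $\xi_z$ has a weak trace $\sigma$ on $\{z=0\}$, with $|\sigma|\leq1$, for which the Gauss--Green formula holds \cite{An}. We define
$$m=(1-\sigma)\mathbf 1_K,\qquad\mbox{so that } 0\leq m\leq2\cdot\mathbf 1_K,$$
and we also regard $m$ as a measure on $\{z=0\}$.

\subsection{The minimizing property}
The first lemma is a variant of the calibration argument in \cite{EW}.

\begin{lemma}\label{min}
Let $\BB\subset\{z<a\}$ be a ball. If $G\triangle E\subset\subset\BB$, then
\begin{equation}\label{almost}
\Per(E;\BB)\leq\Per(G;\BB)+m(\BB).
\end{equation}
Moreover, there are $c_0,\varepsilon_0>0$ depending only on $n$ such that, if $X_0=(y_0,z_0)\in\bar E$, $\BB_\rho(X_0)\subset\{z<a\}$ and $m(\BB_\rho(X_0))\leq\varepsilon_0z_0^n$, then
\begin{equation}\label{density}
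|E\cap\BB_\rho(X_0)|\geq c_0\rho^{n+1}.
\end{equation}
\end{lemma}
\begin{proof}
Replacing $G$ by $G\cap\{z>0\}$ does not increase its perimeter. Let $G_0$ be the trace of $G$ on $\{z=0\}$ and $\nu_G$ its outer normal. The Gauss--Green formula gives
$$\Per(G;\BB)\geq-\int_{\partial^*G\cap\BB\cap\{z>0\}}\xi\cdot\nu_G+\int_{G_0\cap\BB}\sigma=\HH^n(\Sigma\cap\BB)+\int_{K\cap\BB}\sigma,$$
and the right hand side equals $\Per(E;\BB)-m(\BB)$.

Let $V(s)=|E\cap\BB_s(X_0)|$. Taking $G=E\setminus\BB_s(X_0)$ and using the isoperimetric inequality, we get for almost every $s$
\begin{equation}\label{ode}
c_nV(s)^{\frac n{n+1}}\leq\Per(E\cap\BB_s(X_0))\leq2V'(s)+m(\BB_s(X_0)).
\end{equation}
Set $c_0^{1/(n+1)}=c_n/(4n+4)$. Then $(V^{1/(n+1)})'\geq c_0^{1/(n+1)}$ whenever $V>0$ and the last term of \eqref{ode} is at most half of the first. This is the case for $s\leq z_0$, where the last term vanishes. So \eqref{density} holds if $\rho\leq z_0$. If $\rho>z_0$, then $V(z_0)\geq c_0z_0^{n+1}$, and the same condition holds for $z_0\leq s\leq\rho$ once we take $\varepsilon_0=\frac12c_nc_0^{n/(n+1)}$.
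\end{proof}

The lemma is local, so it applies to any solution defined near the ball in question. By symmetry it also holds for $F$, with $m$ replaced by $2\cdot\mathbf 1_{\R^n\setminus K}$.

We will use the divergence theorem for the field $\theta(e_z-\xi)$ several times. If $\theta=\varphi(y)^2(\ell\mp z)$, then $|\xi'|^2\leq2(1-\xi_z)$ and Young's inequality give
\begin{equation}\label{young}
\pm(e_z-\xi)\cdot\nabla\theta\leq2(\ell\mp z)^2|\nabla\varphi|^2 .
\end{equation}
For example, suppose $a=\infty$. The divergence theorem in $E$ with $\theta=\varphi^2(\ell-z)_+$ yields, for $\varphi\in\Lip_c(\R^n)$ and $\ell>0$,
\begin{equation}\label{inward}
\int_\Sigma\varphi^2(\ell-z)_+(1-\xi_z)\leq\frac23\ell^3\int|\nabla\varphi|^2+\ell\int\varphi^2m .
\end{equation}

\subsection{Graphs of bounded height}
For $S\subset\R^n$ let $\Sigma_S=\Sigma\cap(S\times\R)$, and define two measures on $\R^n$ by
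$$\mu(S)=\int_{\Sigma_S}(1-\xi_z),\qquad\tau(S)=\int_{\Sigma_S}|\xi'|^2\leq2\mu(S).$$
Let $F_y=\{z:(y,z)\in F\}$ and $w(y)=|F_y|$. The {\it fold set} $O\subset\R^n$ is the projection of $\Sigma\cap\{\xi_z<0\}$. We say that $F$ has {\it height at most one over} $U$ if $F_y\subset(0,1]$ for all $y\in U$.

\begin{lemma}\label{outward}
Suppose that $F$ has height at most one over an open set $U$. Then
\begin{equation}\label{hardy}
2\int_O\varphi^2\leq\int\varphi^2\,d\mu\leq8\int|\nabla\varphi|^2\quad\mbox{for all }\varphi\in\Lip_c(U).
\end{equation}
If $r\geq1$ and $B_{2r}(y)\subset U$, then
\begin{equation}\label{area}
|O\cap B_r(y)|+\mu(B_r(y))\leq Cr^{n-2},\qquad\HH^n(\Sigma_{B_r(y)})\leq Cr^n .
\end{equation}
For almost every $y\in U\setminus O$ we have $F_y=(0,w(y))$, and this interval is empty if $y\in K$. Finally, $\int_{\Sigma_S}z\xi_z=\int_Sw$ for Borel sets $S\subset\subset U$.
\end{lemma}
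\begin{proof}
With $\theta=\varphi^2(1+z)$, the divergence theorem in $F$ and \eqref{young} give
$$\int_\Sigma\theta(1-\xi_z)+\int_{\R^n\setminus K}\varphi^2(1-\sigma)=\int_F(\xi-e_z)\cdot\nabla\theta\leq8\int|\nabla\varphi|^2 .$$
This is the second inequality in \eqref{hardy}. The projection of $\Sigma$ to $\R^n$ has Jacobian $|\xi_z|$, and $1-\xi_z\geq2(\xi_z)_-$. So the first inequality follows from the area formula.

By Sard's theorem, for almost every $y\in U$ the ray $\{y\}\times(0,\infty)$ meets $\Sigma$ transversally in finitely many points. It starts in $E$ if $y\in K$ and in $F$ otherwise, and it ends in $E$. It passes from $F$ to $E$ exactly at the points where $\xi_z>0$. This proves the last two assertions, and also $\int_{\Sigma_S}\xi_z=|S\setminus K|$. Hence $\HH^n(\Sigma_S)\leq|S|+\mu(S)$, and \eqref{area} follows from \eqref{hardy} with a cutoff function.
\end{proof}

The function $z$ is harmonic on $\Sigma$, and $\Delta_\Sigma z^2=2|\xi'|^2$. The mean value inequality (K4) applies to smooth nonnegative convex functions of $z$ that vanish near $z=0$. By approximation it applies to $z$ and $z^2$. In particular,
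\begin{equation}\label{mv}
z(X_0)\leq C\rho^{-n}\int_{\Sigma\cap\BB_\rho(X_0)}z\quad\mbox{for all }X_0\in\Sigma,\ \rho>0 .
\end{equation}

\begin{lemma}\label{dini}
Suppose that $F$ has height at most one over $B_{24R}$, where $R\geq1$. Then
\begin{equation}\label{sum}
\sum_{r=2^{-i}R\geq1,\ i\geq0}r^{2-n}\tau(B_{3r})\leq C .
\end{equation}
If moreover $\Sigma_{B_{R/2}}$ has a point with $z\geq b>0$, and $R\geq R_0(n,b)$, then $\fint_{B_R}w\geq cb$.
\end{lemma}
\begin{proof}
Let $I(\rho)=\rho^{-n}\int_{\Sigma\cap\BB_\rho}z^2$. For $1\leq r\leq R$ and $\rho\geq6r$ we have $|X|^2\leq\rho^2/2$ on $\Sigma_{B_{3r}}$. So (K4) gives
$$I(12r)-I(6r)\geq cr^{2-n}\tau(B_{3r}).$$
Since $I(12R)\leq C$ by \eqref{area}, we obtain \eqref{sum}. Next, \eqref{mv} and Lemma \ref{outward} give
$$b\leq CR^{-n}\int_{\Sigma_{B_R}}z\leq CR^{-n}\Big(\int_{B_R}w+\mu(B_R)\Big)\leq C\fint_{B_R}w+CR^{-2},$$
which proves the second assertion.
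\end{proof}

We now estimate the capacity of the set over which a definite amount of $E$ lies close to $\{z=0\}$. For $0<\gamma\leq1/4$ let
$$v(y)=|\{z\in(0,2\gamma):(y,z)\in E\}|,\qquad L_\gamma=\Big\{y:\int_{B_\gamma(y)}v\geq c_0\gamma^{n+1}\Big\}.$$
The set $L_\gamma$ is closed. In each dimension we fix a smooth radial probability density $\kappa$ which is supported in $B_2$ and positive on $\bar B_1$.

\begin{lemma}\label{low}
Suppose that $F$ has height at most one over $B_{24r}$, that $\fint_{B_r}w\geq4\gamma$, and that $r\geq r_0(n,\gamma)$. Then there is $N\in\Lip_c(B_{2r})$ such that $0\leq N\leq1$, $N=1$ on $L_\gamma\cap\bar B_r$, and
$$\int|\nabla N|^2\leq C(n,\gamma)\,\tau(B_{3r}).$$
\end{lemma}
\begin{proof}
Let $\tilde v=v*\kappa$. Then $\tilde v\geq2\delta$ on $L_\gamma$ for some $\delta=\delta(n,\gamma)>0$. For test fields $Y$ on $\R^n$ we have $\int v\Div Y=-\int_{\Sigma\cap\{z<2\gamma\}}Y\cdot\xi'$. Hence, for open sets $S$,
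$$|Dv|(S)\leq\HH^n(\Sigma_S)^{1/2}\,\tau(S)^{1/2}.$$
Together with \eqref{area}, this gives $|\nabla\tilde v(y)|^2\leq C\tau(B_2(y))$ in $B_{2r}$, and
$$\int_{B_{2r}}|\nabla\tilde v|^2\leq C\tau(B_{3r}),\qquad\int_{B_r}|v-\tilde v|\leq C|Dv|(B_{r+2})\leq Cr^{n-1}.$$

Since $w\leq1$, the set $\{w\geq2\gamma\}\cap B_r$ has measure at least $2\gamma|B_r|$. At almost every point of this set outside $O$ we have $v=0$, and $|O\cap B_r|\leq Cr^{n-2}$. So for $r\geq r_0$ we have $\tilde v\leq\delta$ on a subset of $B_r$ of measure at least $\gamma|B_r|$. The function $N_0=\min\{1,(\tilde v/\delta-1)_+\}$ vanishes on this subset and equals one on $L_\gamma$. By the Poincar\'e inequality,
$$\int_{B_{2r}}N_0^2\leq C(n,\gamma)\,r^2\int_{B_{2r}}|\nabla N_0|^2 .$$
We take $N=\eta N_0$, where $\eta\in\Lip_c(B_{2r})$ is a cutoff function with $\eta=1$ on $\bar B_r$ and $|\nabla\eta|\leq2/r$.
\end{proof}

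\section{Existence: exhaustion and blow up in a slab}\label{existence}
\subsection{Slab solutions}
\begin{proof}[Proof of Proposition \ref{slab}]
Assume first that $n\geq3$. After a dilation we have $a=1$, so $F$ has height at most one over $\R^n$. Since $\Sigma$ has a point with $z=1/2$, Lemma \ref{dini} gives $\gamma\in(0,1/4]$ such that $\fint_{B_r}w\geq4\gamma$ for all large $r$. For such $r$, Lemma \ref{low} gives $\Capa(L_\gamma\cap\bar B_r)\leq C\tau(B_{3r})$. By \eqref{sum}, the set $L_\gamma$ is thin at infinity.

For almost every $y\in K\setminus O$ the set $F_y$ is empty, so $(y,\gamma)\in\bar E$. Applying \eqref{density} in $\BB_\gamma(y,\gamma)$, we find $y\in L_\gamma$. Thus $K\setminus L_\gamma\subset O$ up to a null set, and \eqref{hardy} shows that $K$ is sparse.

By Lemma \ref{dim3}, this is impossible when $n=3$. A slab solution for $n=2$ would give one for $n=3$ by adding a variable. Hence $n\geq4$.
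\end{proof}

\subsection{The exhaustion}
Fix smooth bounded convex domains $D_j$, $j\geq2$, with $B_j\cap\R^n_+\subset D_j\subset\R^n_+$. The first half of the next proof follows Miranda's method \cite{Mi}.

\begin{proposition}\label{compact}
Let $u_j\in C^2(D_j)\cap C^0(\bar D_j)$ satisfy $\mathcal Mu_j=0$, with $u_j=f$ on $\partial D_j\cap\{x_n=0\}$. Suppose that $u_j(p)$ is bounded for some $p\in\R^n_+$. Then either a subsequence converges locally uniformly in $\R^n_+$ to a solution of \eqref{MSE}--\eqref{BV}, or one of $f,-f$ is the boundary value of a slab solution.
\end{proposition}
\begin{proof}
Let $E_j$ and $F_j$ be the subgraph and the epigraph of $u_j$. By \eqref{almost} their perimeters are locally uniformly bounded. So a subsequence converges in $L^1_{loc}$ to the subgraph $E_\infty$ and the epigraph $F_\infty$ of a function $u:\R^n_+\to[-\infty,+\infty]$. Let $P=\{u=+\infty\}$ and $Q=\{u=-\infty\}$.

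By \eqref{almost} and (K1), the set $E_\infty$ minimizes perimeter in every ball which misses $\bar K\times\{0\}$. As $s\to+\infty$, the translates $E_\infty-se_t$ converge to $P\times\R$. The translates $\bar K-se_t$ leave every compact set, since $f$ is locally bounded. Hence $P\times\R$ minimizes perimeter in $\R^{n+1}$. By (K2), up to a null set $P=\{x_n>a\}$ for some $a\in[0,\infty]$. The same argument applies to $Q$. As $P$ and $Q$ are disjoint, one of them is null. After changing all signs if necessary, we may assume that $Q$ is null.

Let $x$ be a point with $0\leq x_n<a$, and let $2\rho<a-x_n$. Fix $s$ so large that $\BB_{2\rho}(x,s)$ misses $\bar K\times\{0\}$ and $|E_\infty\cap\BB_{2\rho}(x,s)|<c_0\rho^{n+1}$. For large $j$ the same inequality holds for $E_j$. Then \eqref{density} shows that $\bar E_j$ misses $\BB_\rho(x,s)$, so $u_j<s$ near $x$. The same argument for $F_j$ shows that the $u_j$ are locally uniformly bounded from below in $\overline{\R^n_+}$, and that $u_j\to+\infty$ in $\{x_n>a\}$. In particular $a\geq p_n>0$. By (K5), a subsequence converges in $\{0<x_n<a\}$ to a smooth solution $u$ which attains $f$ continuously. If $a=\infty$, we are done.

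Let $a<\infty$, and suppose that $u$ does not tend to $+\infty$ locally uniformly as $x_n\to a$. Then the closure of $F_\infty=\{0<z<a,\ t>u\}$ meets $\{z=a\}$. Since $F_\infty$ minimizes perimeter in $\{z>0\}$, (K3) shows that its boundary contains this whole hyperplane. By the density estimate for minimizers, $|F_\infty\cap\BB_{a/2}(X)|\geq ca^{n+1}$ for $X=(0,t,a)$ and every $t$. Letting $t\to-\infty$, we contradict $|Q|=0$. So $u$ is a slab solution.
\end{proof}

Sequences of this kind are easy to produce. For $c\in\R$, use (K5) to solve $\mathcal Mu=0$ in $D_j$ with the boundary value $f(x')+cx_n$. By the maximum principle, the solution is continuous and nondecreasing in $c$, and it differs from $cx_n$ by at most $\max_{\partial D_j}|f|$. So for each $s\in\R$ we can choose $c$ such that the solution $u_{j,s}$ satisfies
\begin{equation}\label{family}
u_{j,s}(e_n)=s,\qquad\mbox{and then}\quad u_{j,s}\leq u_{j,s'}\ \mbox{ for }s\leq s'.
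\end{equation}

\begin{proof}[Proof of existence in Theorem \ref{main}]
Suppose that $n\leq3$, or that neither $\{t<f\}$ nor $\{t>f\}$ is sparse. By Proposition \ref{slab}, neither $f$ nor $-f$ is the boundary value of a slab solution. Now apply Proposition \ref{compact} to $u_{j,0}$.
\end{proof}

\section{Nonexistence}\label{nonexistence}
Since $m\leq2\cdot\mathbf 1_K$, Proposition \ref{nonex} is a special case of the following statement. We will need the general form in Section \ref{mc}.

\begin{proposition}\label{liouville}
Let $n\geq4$. There is no solution of \eqref{MSE}--\eqref{BV} for which
\begin{equation}\label{H}
\int\varphi^2m\leq\Lambda\int|\nabla\varphi|^2+\Lambda\int_A\varphi^2\quad\mbox{for all }\varphi\in\Lip_c(\R^n),
\end{equation}
where $\Lambda$ is a constant and $A$ is a closed set which is thin at infinity.
\end{proposition}

Suppose that $u$ is such a solution, and set
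$$h(R)=\sup\{z:(y,z)\in F,\ |y|<R\}.$$
Since $u$ is finite, $F$ has points of every height. So $h(R)\to\infty$ as $R\to\infty$.

\begin{lemma}\label{sublinear}
The function $h$ is finite, and $h(R)=o(R)$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Thinness gives $\Capa(A\cap\bar B_R)=o(R^{n-2})$. Hence $|A\cap B_R|=o(R^n)$ by the Sobolev inequality, and $m(B_R)=o(R^n)$ by \eqref{H}.

Let $V(s)=|E\cap\BB_s|$, and let $\varepsilon\in(0,c_0)$ be small. By \eqref{ode} there is $s_0$ such that $(V^{1/(n+1)})'\geq c_0^{1/(n+1)}$ for almost every $s\geq s_0$ with $V(s)\geq\frac\varepsilon2s^{n+1}$. Therefore one of the following cases occurs.

{\it Case 1. $V(s)<\varepsilon s^{n+1}$ for all $s\geq s_0$.} Averaging \eqref{ode} over $s\in(\rho,2\rho)$, we get $\HH^n(\Sigma\cap\BB_\rho)\leq C\varepsilon\rho^n$ for all large $\rho$. Let $H(\rho)=\sup_{\Sigma\cap\BB_\rho}z$, so that $0<H(\rho)\leq\rho$ for large $\rho$. If $\varepsilon=\varepsilon(n)$ is small enough, \eqref{mv} gives $H(\rho/2)\leq H(\rho)/4$ for all large $\rho$. Then $H(\rho)\leq4^{-i}H(2^i\rho)\leq2^{-i}\rho$ for all $i$, which is absurd.

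{\it Case 2. $V(s)\geq\varepsilon s^{n+1}$ for all large $s$.} By \eqref{almost} and (K1), every sequence $E/R_j$ with $R_j\to\infty$ has a subsequence converging to a minimizer in $\R^{n+1}$. The limit lies in $\{z>0\}$ and has positive measure in every ball centered at the origin. By (K2) it equals $\{z>0\}$. So $|F\cap\BB_R|=o(R^{n+1})$. Applying \eqref{density} to $F$ in the balls $\BB_z(X)$, we conclude that $z=o(|X|)$ as $X=(y,z)\to\infty$ in $F$. The lemma follows.
\end{proof}

We will contradict this lemma by showing that the mean height of $F$ cannot drop much from large scales to small ones. To compare means we use, in dimension $d$, the radial function $\zeta_r\in C^{1,1}(\R^d)$ which vanishes outside $B_r$ and satisfies
$$\Delta\zeta_r=\frac{\mathbf 1_{B_r}}{|B_r|}-\frac{\mathbf 1_{B_{r/2}}}{|B_{r/2}|}.$$
We have $0\leq\zeta_r\leq Cr^{2-d}$ and $|\nabla\zeta_r|\leq Cr^{1-d}$, and $\zeta_r\geq cr^{2-d}$ in $B_{r/2}$.

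\begin{proof}[Proof of Proposition \ref{liouville}]
The proof has four steps.

{\it Step 1. Normalization.} Choose $R_j\geq j$ with $h(R_j)/R_j\geq\frac12\sup_{\rho\geq j}h(\rho)/\rho$, and let $M=h(48R_j)$. Then $M\leq96h(R_j)$. As $j\to\infty$ we have $M\to\infty$ and, by Lemma \ref{sublinear}, $R:=2R_j/M\to\infty$.

We dilate $\R^{n+1}$ by $1/M$ and keep the notation, except that $h$ still refers to the original graph. Now $F$ has height at most one over $B_{24R}$, and $\Sigma_{B_{R/2}}$ has a point with $z\geq1/100$. By Lemma \ref{dini}, there is $\gamma=\gamma(n)\in(0,1/8]$ such that for large $j$
\begin{equation}\label{start}
\fint_{B_R}w\geq8\gamma .
\end{equation}
The hypothesis \eqref{H} becomes
\begin{equation}\label{H2}
\int\varphi^2m\leq\lambda\int|\nabla\varphi|^2+\Lambda\int_A\varphi^2,\qquad\lambda=\Lambda M^{-2}.
\end{equation}
As $j\to\infty$ we have $\lambda\to0$ and
$$\omega:=\int_1^\infty\Capa(A\cap\bar B_r)\,r^{1-n}\,dr\to0,$$
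because $\omega$ is the tail from $M$ on of the original Wiener integral.

{\it Step 2. The estimate in a low layer.} Fix $k\in(0,\gamma/2]$, to be chosen depending only on $n$, and set
$$T(r)=\int_{\Sigma_{B_r}\cap\{k\leq z\leq2k\}}|\xi'|^2 .$$
Let $r_0\geq2$ be the radius from Lemma \ref{low}. We claim that, for $j$ large, if $r_0\leq r\leq R$ and $\fint_{B_r}w\geq4\gamma$, then
\begin{equation}\label{layer}
T(r)\leq Ck^2\tau(B_{3r})+C'\Capa(A\cap\bar B_{2r}).
\end{equation}
Here and below $C'$ may depend on $k$ and $\Lambda$, while $C$ depends only on $n$.

Take $\psi\in\Lip_c(\R^n)$ with $0\leq\psi\leq1$ and $\psi=1$ on $A\cap\bar B_{2r}$. For a large constant $D$, let
$$\hat\psi=\min\{1,\psi+D\,\psi*\kappa\},\qquad\mbox{so that }\|\nabla\hat\psi\|_{L^2}\leq(1+D)\|\nabla\psi\|_{L^2}.$$
Suppose $y\in B_r$ and $\hat\psi(y)<1$. Applying \eqref{H2} to a cutoff function supported in $B_1(y)$, we get
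$$m(B_\gamma(y))\leq C\lambda+\Lambda|A\cap B_1(y)|\leq C\lambda+C\Lambda/D\leq\varepsilon_0k^n,$$
provided $D=D(n,k,\Lambda)$ and $j$ are large. Suppose in addition that $(y,z)\in\Sigma$ for some $z\in[k,2k]$. Then \eqref{density} applies in $\BB_\gamma(y,z)$, a ball which lies in $\{z<2\gamma\}$. Hence $y\in L_\gamma$.

Let $N$ and $\eta$ be as in Lemma \ref{low} and its proof, and set
$$\varphi_1=N(1-\hat\psi),\qquad\varphi_2=\eta\hat\psi .$$
We have just shown that $\varphi_1+\varphi_2=1$ on the projection of $\Sigma_{B_r}\cap\{k\leq z\leq2k\}$. Therefore
$$T(r)\leq4\int_{\Sigma\cap\{k\leq z\leq2k\}}\varphi_1^2(1-\xi_z)+4\int\varphi_2^2\,d\mu .$$
The function $\varphi_1$ vanishes on $A$. So by \eqref{inward} with $\ell=3k$ and by \eqref{H2}, the first integral is at most $(18k^2+3\lambda)\int|\nabla\varphi_1|^2$. Once $\lambda\leq k^2$, Lemma \ref{low} bounds this by $Ck^2\tau(B_{3r})+C'\int|\nabla\psi|^2$. By \eqref{hardy} and the classical Hardy inequality, the second integral is at most
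$$8\int|\nabla\varphi_2|^2\leq C\int|\nabla\hat\psi|^2\leq C'\int|\nabla\psi|^2 .$$
Taking the infimum over $\psi$, we obtain \eqref{layer}.

{\it Step 3. The change of the mean height.} Let $\beta(z)$ be smooth, with $\beta=0$ for $z\leq k$, $\beta=1$ for $z\geq2k$, and $0\leq\beta'\leq2/k$. Set
$$w_\beta(y)=\int_{F_y}\beta(z)\,dz,\qquad J(r)=\fint_{B_r}w_\beta .$$
Then $w-2k\leq w_\beta\leq w$. Let $\zeta=\zeta_r$ with $1\leq r\leq R$. The first variation of $\Sigma$ along $\zeta(y)\beta(z)e_z$ vanishes, that is,
$$\int_\Sigma\beta\,\xi_z\,\xi'\cdot\nabla\zeta=\int_\Sigma\zeta\beta'|\xi'|^2 .$$
The divergence theorem in $F$ gives $\int w_\beta\Delta\zeta=\int_\Sigma\beta\,\xi'\cdot\nabla\zeta$. Combining these identities and using \eqref{area}, we get
\begin{align*}
J(r)-J(r/2)&=\int_\Sigma\zeta\beta'|\xi'|^2+\int_\Sigma\beta(1-\xi_z)\,\xi'\cdot\nabla\zeta\\
&\leq\frac Ck\,r^{2-n}T(r)+\frac Cr .
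\end{align*}
Since $w\geq w_\beta$, Step 2 shows that if $r_0\leq r\leq R$ and $J(r)\geq4\gamma$, then
\begin{equation}\label{drop}
J(r)-J(r/2)\leq Ck\,r^{2-n}\tau(B_{3r})+C'r^{2-n}\Capa(A\cap\bar B_{2r})+\frac Cr .
\end{equation}

{\it Step 4. Iteration.} Let $r_1\geq r_0$. By \eqref{sum}, the sum of the right hand side of \eqref{drop} over all $r=2^{-i}R\geq r_1$ is at most
$$Ck+C'\omega+C/r_1 .$$
We fix $k$ and $r_1$, depending only on $n$, so that the first and third terms are at most $\gamma$. For $j$ large the second term is also at most $\gamma$.

By \eqref{start} we have $J(R)\geq7\gamma$. By induction on $i$, it follows that $J(2^{-i}R)\geq4\gamma$ as long as $2^{-i}R\geq r_1/2$. In particular, $w\geq4\gamma$ at some point of $B_{r_1}$. In the original scale this says that
$$h(r_1M)\geq4\gamma M .$$
Since $r_1$ and $\gamma$ depend only on $n$ and $M\to\infty$, this contradicts Lemma \ref{sublinear}.
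\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
Sufficiency was proved in Section \ref{existence}. Necessity follows from Proposition \ref{nonex}, applied to $f$ and to $-f$.
\end{proof}

\section{The foliation structure}\label{foliation}
\begin{proof}[Proof of the third part of Theorem \ref{main}]
Suppose that \eqref{MSE}--\eqref{BV} has a solution. By Propositions \ref{slab} and \ref{nonex}, neither $f$ nor $-f$ is the boundary value of a slab solution. So the first alternative always holds in Proposition \ref{compact}. Apply it to the functions \eqref{family} and take a diagonal subsequence. We obtain solutions $u_s$, $s\in\mathbf Q$, which are nondecreasing in $s$ and satisfy $u_s(e_n)=s$.

For $s$ in a bounded interval, the $u_s$ lie between two fixed solutions. By (K5), their gradients are uniformly bounded on compact subsets of $\R^n_+$. For $s<s'$, the function $u_{s'}-u_s\geq0$ therefore solves a locally uniformly elliptic equation in divergence form, and it equals $s'-s$ at $e_n$. The Harnack inequality gives
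\begin{equation}\label{bilip}
C^{-1}(s'-s)\leq u_{s'}-u_s\leq C(s'-s)
\end{equation}
on each compact subset of $\R^n_+$, where $C$ depends on the subset and on the interval. So the family extends continuously to all $s\in\R$. Each $u_s$ solves \eqref{MSE}. It also satisfies \eqref{BV}, because it lies between two solutions of \eqref{MSE}--\eqref{BV}.

It remains to see that $u_s(p)\to\pm\infty$ as $s\to\pm\infty$, for every $p\in\R^n_+$. Suppose that $u_j(p)$ stays bounded as the integer $j$ tends to $+\infty$. Then Proposition \ref{compact}, applied to $u_j|_{D_j}$, shows that $u_j(e_n)=j$ is bounded along a subsequence, which is false. The case $s\to-\infty$ is the same. Thus $(x,s)\mapsto(x,u_s(x))$ is a bijection. By \eqref{bilip} and the gradient bound, it is a locally bi-Lipschitz homeomorphism.
\end{proof}

\section{Mean convex domains}\label{mc}
\subsection{Domains containing a half space}
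Let $\Omega\subsetneq\R^n$ be a mean convex $C^2$ domain which contains a half space. We choose coordinates in which $\sup\{x_n:x\notin\Omega\}=0$. Let $d=n-1$ and
$$g(x')=\max\big\{-1,\ \sup\{x_n:(x',x_n)\notin\Omega\}\big\},\qquad Z=\{g=-1\}\subset\R^d .$$
Then $g$ is upper semicontinuous, $\sup g=0$ and $\{x_n>g\}\subset\Omega$. Moreover, $(x',g(x'))\in\partial\Omega$ for $x'\notin Z$.

Suppose that a smooth function touches $g$ from above. If it does so at a point of $Z$, it has a local minimum there. Otherwise its epigraph touches $\partial\Omega$ from inside. In both cases its mean curvature at that point is nonnegative, so $\mathcal Mg\geq0$ in the viscosity sense. The sup-convolutions
$$g_\varepsilon(x')=\max_{p\in\R^d}\big(g(p)-|x'-p|^2/\varepsilon\big)$$
take values in $[-1,0]$ and decrease to $g$ as $\varepsilon\to0$. They are Lipschitz and semiconvex, and they satisfy $\mathcal Mg_\varepsilon\geq0$ almost everywhere (see \cite[Chapter 5]{CC}). By semiconvexity this inequality also holds weakly. Set $W_\varepsilon=\sqrt{1+|\nabla g_\varepsilon|^2}$ and $q_\varepsilon=W_\varepsilon-1$.

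\begin{lemma}\label{envelope}
We have
\begin{equation}\label{q}
\int\varphi^2q_\varepsilon\leq4\int|\nabla\varphi|^2\quad\mbox{for all }\varphi\in\Lip_c(\R^d).
\end{equation}
If $n\leq3$, then $\Omega$ is a half space. If $n\geq4$, then $Z\times\R$ is sparse in $\R^n$.
\end{lemma}
\begin{proof}
Let $v_\varepsilon=1+g_\varepsilon\in[0,1]$. Note that $q_\varepsilon\leq|\nabla v_\varepsilon|^2/W_\varepsilon$ and $(1-W_\varepsilon^{-1})|\nabla v_\varepsilon|\leq q_\varepsilon$. Testing $\mathcal Mg_\varepsilon\geq0$ with $v_\varepsilon\varphi^2$ gives \eqref{q}. In particular $\int_{B_r(p)}q_\varepsilon\leq Cr^{d-2}$ for every ball. Testing with $v_\varepsilon\zeta_r$ gives
$$\int\zeta_rq_\varepsilon\leq\frac12\int v_\varepsilon^2\Delta\zeta_r+\int q_\varepsilon|\nabla\zeta_r|\leq\frac12\fint_{B_r}v_\varepsilon^2-\frac12\fint_{B_{r/2}}v_\varepsilon^2+\frac Cr .$$
Summing over dyadic radii, we get
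\begin{equation}\label{qsum}
\sum_{r=2^i\geq1}r^{2-d}\int_{B_r}q_\varepsilon\leq C .
\end{equation}
If $d\leq2$, this forces $q_\varepsilon=0$. Then $g\equiv0$, and $\Omega=\R^n_+$ because $\Omega$ is connected. From now on let $d\geq3$.

We first claim that, for all large $r$,
\begin{equation}\label{abp}
|\{g\geq-1/4\}\cap B_r|\geq cr^d .
\end{equation}
We slide paraboloids as in \cite{Sav,DMYZ}. Fix $p_0$ with $g(p_0)\geq-1/8$, and let $r\geq1$. For $p\in B_r(p_0)$, the maximum of $g_\varepsilon(x')-|x'-p|^2/(8r^2)$ is at least $-1/4$. At a maximum point we therefore have
$$g_\varepsilon\geq-1/4,\qquad|x'-p|\leq\sqrt2\,r,\qquad p=x'-4r^2\nabla g_\varepsilon(x'),\qquad|\nabla g_\varepsilon|\leq1 .$$
By semiconvexity, the map $x'\mapsto p$ is Lipschitz on the set of these points. Almost everywhere on this set we have $D^2g_\varepsilon\leq I/(4r^2)$ and $\mathcal Mg_\varepsilon\geq0$, hence $|D^2g_\varepsilon|\leq Cr^{-2}$. So the Jacobian of the map is at most $C$, and the area formula gives $|\{g_\varepsilon\geq-1/4\}\cap B_{3r}(p_0)|\geq cr^d$. Letting $\varepsilon\to0$, we obtain \eqref{abp}.

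Now let $v=1+g$, $\tilde v=v*\kappa$ and $\tilde v_\varepsilon=v_\varepsilon*\kappa$. Since $|\nabla v_\varepsilon|\leq q_\varepsilon+\sqrt{2q_\varepsilon}$, for $r\geq1$ we have
$$|\nabla\tilde v_\varepsilon(x')|^2\leq C\int_{B_2(x')}q_\varepsilon,\qquad\int_{B_r}|v_\varepsilon-\tilde v_\varepsilon|\leq Cr^{d-1}.$$
Let $\varepsilon\to0$. The first bound and \eqref{qsum} give $\sum_{r=2^i\geq1}r^{2-d}\int_{B_r}|\nabla\tilde v|^2<\infty$. The second bound and \eqref{abp} show that $\tilde v\geq1/2$ on a fixed fraction of $B_r$ for all large $r$. Let $A'=\{\tilde v\leq1/4\}$. Cutting off $\min\{1,(2-4\tilde v)_+\}$ as in Lemma \ref{low}, we get $\Capa(A'\cap\bar B_r)\leq C\int_{B_{2r}}|\nabla\tilde v|^2$ for large $r$. So $A'$ is thin at infinity in $\R^d$.

Finally, let $\Phi(s)=\sqrt{1+s^2}-1$. Jensen's inequality gives
$$\Phi\Big(\frac{\tilde v_\varepsilon-v_\varepsilon}2\Big)(x')\leq\int\!\!\int_0^1q_\varepsilon(x'-sp)\,\kappa(p)\,ds\,dp .$$
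The right hand side is an average of translates of $q_\varepsilon$, so it also satisfies \eqref{q}. On $Z\setminus A'$ we have $\tilde v-v>1/4$. Letting $\varepsilon\to0$, we conclude that
$$\Phi(1/8)\int_{Z\setminus A'}\varphi^2\leq4\int|\nabla\varphi|^2 .$$
Applying this on each slice, we see that $(Z\setminus A')\times\R$ supports a Hardy inequality in $\R^n$. The set $A'\times\R$ is thin at infinity by \eqref{product}. Hence $Z\times\R$ is sparse.
\end{proof}

\begin{proof}[Proof of the third part of Theorem \ref{meanconvex}]
Suppose that there is a solution with the boundary value $|x|^2$. Change its sign, and choose the coordinates above so that the original origin lies on the $x_n$-axis. We obtain a solution $u$ in $\Omega$ with $u\leq-|x'|^2$ on $\partial\Omega$. Let $E\subset\Omega\times\R$ be its subgraph, and define $\Sigma$ and $\xi$ as before.

The restriction of $u$ to $\{x_n\geq1\}$ is a solution in a half space. The function $m$ associated with it is $m(y)=(1-\xi_z(y,1))\mathbf 1_E(y,1)$. We will verify \eqref{H}.

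Let $\theta=\varphi(y)^2(2-z)$ and $\varepsilon<1/2$. Apply the divergence theorem to $\theta(e_z-\xi)$ in $E\cap\{g_\varepsilon+\varepsilon<z<1\}$. The contribution of $\Sigma$ is nonnegative, and that of $\{z=1\}$ is $\int\varphi^2m$. The contribution of $\{z=g_\varepsilon+\varepsilon\}$ is at least $-6\int_{S_\varepsilon}\varphi^2W_\varepsilon$, where
$$S_\varepsilon=\{y:(y,g_\varepsilon(x')+\varepsilon)\in E\}.$$
By \eqref{young}, and by \eqref{q} on each slice,
$$\int\varphi^2m\leq C\int|\nabla\varphi|^2+6\int_{S_\varepsilon}\varphi^2 .$$

Let $\Pi=\{t\leq-|x'|^2\}$. If $y=(x',t)\notin(Z\times\R)\cup\Pi$, then $(x',g(x'))\in\partial\Omega$ and $u(x',g(x'))<t$. By the continuity of $u$, we have $y\notin S_\varepsilon$ for small $\varepsilon$. Letting $\varepsilon\to0$, we get
$$\int\varphi^2m\leq C\int|\nabla\varphi|^2+6\int_{(Z\times\R)\cup\Pi}\varphi^2 .$$
By \eqref{product} we have $\Capa(\Pi\cap\bar B_r)\leq Cr^{1+(n-3)/2}$, so $\Pi$ is thin at infinity for $n\geq4$. Together with Lemma \ref{envelope}, this gives \eqref{H} and contradicts Proposition \ref{liouville}.
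\end{proof}

\subsection{Domains containing no half space}
\begin{proof}[Proof of the first two parts of Theorem \ref{meanconvex}]
If $\Omega$ contains a half space, the assertions follow from the third part when $n\geq4$, and from Lemma \ref{envelope} and Theorem \ref{main} when $n\leq3$. So let $n\leq7$, and suppose that $\Omega$ contains no half space.

Extend the boundary value $f$ continuously to $\R^n$. Choose $\rho_j\to\infty$ such that $\partial B_{\rho_j}$ is transversal to $\partial\Omega$. By (K5) there are solutions $u_j$ in $\Omega\cap B_{\rho_j}$ which attain $f$ continuously on $\partial\Omega\cap B_{\rho_j}$. Consider a fixed ball which misses $\{x\in\partial\Omega,\ t\leq f(x)\}$. For large $j$, the calibration in Lemma \ref{min} shows that the subgraph of $u_j$ minimizes perimeter in this ball among subsets of $\Omega\times\R$, and that it satisfies \eqref{density} there. As in Proposition \ref{compact}, we pass to a limit $u$ and translate vertically. We find that $P=\{u=+\infty\}$ minimizes perimeter among subsets of $\Omega$, under compactly supported changes.

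Suppose that $P$ is not null. Near a point of $\partial\Omega$, write $\partial\Omega$ as a graph and extend its outer normal to be constant in the graph direction. This unit field has nonnegative divergence. So intersecting with $\Omega$ does not increase the perimeter of a competitor which differs from $P$ only near that point. Thus $P$ minimizes perimeter in small balls without any constraint. By (K6), $\partial P$ is a smooth properly embedded minimal hypersurface.

All compactly supported deformations of $P$ into itself are admissible. Hence $\partial P$ is stable, and comparison with $P\setminus B_r$ gives $\HH^{n-1}(\partial P\cap B_r)\leq Cr^{n-1}$. By (K6), $\partial P$ is a finite union of parallel hyperplanes. Since $P$ contains no half space, it is a finite union of slabs. But then $P\setminus B_r$ has smaller perimeter than $P$ in $B_{2r}$ for large $r$, a contradiction.

So $P$ is null, and the same is true for $\{u=-\infty\}$. As in Proposition \ref{compact}, the $u_j$ are then locally uniformly bounded in $\bar\Omega$. By (K5), a subsequence converges to a solution which attains $f$.
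\end{proof}

\appendix
\section{Some preliminary results}\label{app}
\subsection{Known results}
\begin{itemize}
\item[(K1)] Suppose that $\Per(E_j;\BB)\leq\Per(G;\BB)+\varepsilon_j$ whenever $G\triangle E_j\subset\subset\BB$, where $\varepsilon_j\to0$. Then a subsequence of $E_j$ converges in $L^1_{loc}(\BB)$ to a perimeter minimizer in $\BB$. The same holds if all sets and competitors are required to lie in a fixed set. This is the usual compactness argument, see \cite[Chapter 9]{Gi}.
\item[(K2)] A set which minimizes perimeter in $\R^{n+1}$ and lies in a half space is, up to a null set, empty or a half space \cite[Chapter 17]{Gi}.
\item[(K3)] Suppose that the boundary of a set is area minimizing near a hyperplane, lies on one side of it, and touches it. Then it contains the hyperplane \cite{SW}.
\item[(K4)] Let $\Sigma^n$ be minimal, and let $\psi\geq0$ be a smooth function on $\Sigma$ whose support is closed in $\R^{n+1}$. Then $I(\rho)=\rho^{-n}\int_{\Sigma\cap\BB_\rho(X_0)}\psi$ satisfies, in the sense of distributions \cite[Chapter 1]{CM},
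$$I'(\rho)\geq\frac12\rho^{-n-1}\int_{\Sigma\cap\BB_\rho(X_0)}(\rho^2-|X-X_0|^2)\,\Delta_\Sigma\psi .$$
\item[(K5)] In a bounded mean convex $C^2$ domain, $\mathcal Mu=0$ is solvable for every continuous boundary value \cite{JS}. In a bounded Lipschitz open set and for continuous data, there is a solution which attains the data continuously at every point near which the boundary is $C^2$ and mean convex \cite[Chapters 14, 15]{Gi}. Locally uniformly bounded solutions satisfy uniform interior estimates for all derivatives. They are also equicontinuous at such a boundary point if they have the same continuous boundary value near it \cite[Section 14.5, Chapter 16]{GT}.
\item[(K6)] Let $n\leq7$. Perimeter minimizers in open subsets of $\R^n$ have smooth boundary \cite{Gi}. A properly embedded two-sided stable minimal hypersurface of $\R^n$, whose area in $B_r$ is $O(r^{n-1})$, is a finite union of parallel hyperplanes \cite{SS}.
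\end{itemize}

\subsection{Sparse sets}
Let $n\geq4$, and let $S\subset\R^{n-1}$ be closed. Multiply a test function for $S\cap\bar B_r$ by a cutoff function of the ball $B_{2r}\subset\R^n$, and use the classical Hardy inequality in $\R^{n-1}$. This gives
\begin{equation}\label{product}
\Capa_{\R^n}\big((S\times\R)\cap\bar B_r\big)\leq Cr\,\Capa_{\R^{n-1}}(S\cap\bar B_r).
\end{equation}

\begin{lemma}\label{dim3}
Let $K\subset\R^n$ be sparse, with $A$ and $\Lambda$ as in \eqref{sparse}. There is $b_0$ with the following property. If $K$ contains a cylinder $\mathcal C=B^{n-1}_b\times(s,s+r)$ with $b_0\leq b\leq r$, then
$$\Capa(A\cap\bar{\mathcal C})\geq\begin{cases}c\,r\,b^{n-3},&n\geq4,\\ c\,r/\log(2r/b),&n=3.\end{cases}$$
In particular, the subgraph of a continuous function on $\R^2$ is never sparse in $\R^3$.
\end{lemma}
\begin{proof}
Apply \eqref{sparse} to a cutoff function of $\mathcal C$ at scale $b$. We get $|\mathcal C\setminus A|\leq C\Lambda rb^{n-3}\leq|\mathcal C|/2$ if $b_0$ is large. For a compact set $S$ of positive measure, pairing a test function with the Newtonian potential of $\mathbf 1_S$ gives
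$$\Capa(S)\geq c\,|S|\Big/\sup_y\int_S|y-y'|^{2-n}\,dy' .$$
For $S\subset\bar{\mathcal C}$ the supremum is at most $Cb^2$ if $n\geq4$, and at most $Cb^2\log(2r/b)$ if $n=3$. This proves the estimate.

A subgraph in $\R^3$ contains $B^2_{b_0}\times(-2r,-r)$ for all large $r$. If it were sparse, we would have $\Capa(A\cap\bar B_{3r})\geq cr/\log r$ for large $r$, and $A$ would not be thin at infinity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
1. For all large $r$, the subgraph and the epigraph each contain a cylinder in $B_{3r}$ of length $r$ and of radius comparable to $r$. By Lemma \ref{dim3}, neither is sparse.

2. The subgraph contains a half space, so it is not sparse. Let $b(r)=\min\{r,\chi^{-1}(r)\}$ for large $r$. By \eqref{product}, the part of the closed epigraph in $\bar B_r$ has capacity at most $Crb(r)^{n-3}$. So the closed epigraph is thin at infinity if the integral converges. (This is the classical test for a thorn \cite{IM}.) On the other hand, the epigraph contains $B^{n-1}_{b(r)}\times(r,2r)$. By Lemma \ref{dim3}, it is not sparse if the integral diverges.

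3. If $S\subset\R^{n-1}$ has finite measure, the H\"older and Sobolev inequalities give $\int_S\varphi^2\leq C|S|^{2/(n-1)}\int|\nabla\varphi|^2$. So $S\times\R$ is sparse, and changing $f$ on $S$ does not affect the criterion.
\end{proof}

\begin{remark}
Both ingredients in the definition of a sparse set are needed. Let $n\geq4$. The epigraph of $|x'|^2$ contains arbitrarily large balls, so it does not support a Hardy inequality. Now change $|x'|^2$ on a set of finite measure so that it vanishes on all spheres $\{|x'|=j\}$, $j\in\mathbf N$. Then neither the closed subgraph nor the closed epigraph is thin at infinity, and still there is no solution.
\end{remark}

\end{document}
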